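\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assume}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Reel}{\operatorname{Re}}
\newcommand{\bj}{{\bf j}}
\newcommand{\bl}{{\bf l}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\jY}{\langle Y\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\sn}{\sqrt\nu}
\newcommand{\ls}{\lesssim}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Sharp stability threshold for Prandtl expansions\\ around a concave boundary layer}
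\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the power of the viscosity $\nu$ that governs the Gevrey stability of concave boundary layer expansions, not necessarily of shear type. In the Gevrey class $\frac32$, initial errors and remainders of size $\nu^\beta$ remain under control for every $\beta>\frac5{12}$, and this is false for $\beta<\frac5{12}$. For perturbations that carry no boundary layer of their own, the critical exponent is $\frac16$. The exponents obtained in \cite{GMM2} were $\frac94$ for the initial error and $\frac{11}4$ for the remainder. We treat all Gevrey indices in $(1,\frac32]$.
\end{abstract}

\section{Introduction}

We study the Navier-Stokes equations with small viscosity in $\T\times\R_+$:
\begin{equation}\label{ns}
\pa_tu^\nu+u^\nu\cdot\na u^\nu-\nu\Delta u^\nu+\na p^\nu=0,\qquad \na\cdot u^\nu=0,\qquad u^\nu|_{y=0}=0 .
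\end{equation}
According to Prandtl's theory, $u^\nu$ should stay close to a two-scale expansion
\begin{equation}\label{prandtl}
v=\sum_{i=0}^N\nu^{\frac i2}U^{E,i}(t,x,y)+\sum_{i=0}^N\nu^{\frac i2}\big(V_1^{bl,i},\sn\,V_2^{bl,i}\big)(t,x,Y),\qquad Y=\frac y{\sn},
\end{equation}
whose boundary layer profiles decrease rapidly in $Y$. Justifying this prediction means estimating $w=u^\nu-v$, which solves
\begin{equation}\label{pns}
\begin{aligned}
&\pa_tw+v\cdot\na w+w\cdot\na v-\nu\Delta w+\na P=-w\cdot\na w+r,\\
&\na\cdot w=0,\qquad w|_{y=0}=0,\qquad w|_{t=0}=w_0,
\end{aligned}
\end{equation}
on a time interval independent of $\nu$. Here $r$ is the remainder left by $v$.

This was achieved for analytic data by Sammartino and Caflisch \cite{SC}, and later under analyticity near the wall only \cite{Mae,KNVW}. Profiles with inflection points may be Rayleigh unstable, and then no such result holds in Sobolev spaces \cite{Gre,GN}. Concave profiles are only subject to the weaker Tollmien-Schlichting instability \cite{GGN}, which amplifies the frequency $k$ at a rate $k^{2/3}$. The Gevrey class $\frac32$ is therefore the natural limit for them.

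Stability in this class is known when the perturbation is smaller than a large power of $\nu$. For steady, strictly concave shear flows, G\'erard-Varet, Maekawa and Masmoudi \cite{GMM1} allowed the size $\nu^{3/2}$. Chen, Wu and Zhang \cite{CWZ} improved this to $\nu^{\frac98+}$, and asked whether $\nu^{1/2}$ can be reached. General concave expansions were treated in \cite{GMM2}, with $w_0$ of size $\nu^{9/4}$ and $r$ of size $\nu^{11/4}$. To our knowledge these are the best exponents to date.

\emph{The aim of this paper is to determine the critical exponent for general concave expansions.} In the Gevrey class $s\in(1,\frac32]$ it is
\[
\beta_s=\frac34-\frac1{2s},\qquad\text{so that }\ \beta_{3/2}=\frac5{12}.
\]
Three comments can be made before the statements.
\begin{itemize}
\item Our estimates for the linearized system
\begin{equation}\label{ps}
\pa_tw+u\cdot\na w+w\cdot\na u-\nu\Delta w+\na P=F,\quad \na\cdot w=0,\quad w|_{y=0}=0,\quad w|_{t=0}=w_0
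\end{equation}
lose no power of $\nu$.
\item Concavity is needed only modulo a H\"older continuous term. For $s=\frac32$, one may add to the concave layer a function of order one in $C^{\frac13+}$, with conormal regularity and with no sign condition. This is what allows large perturbations.
\item Since $\beta_s<\frac12$, remainders of size $\nu^{1/2}$ are allowed. This is the size left by the leading Euler and Prandtl profiles, once the normal trace of the latter is lifted.
\end{itemize}

\section{Statements of the results}\label{sec.stat}

Fix $s\in(1,\frac32]$ and let $\nu\in(0,1]$. Set $\jY=1+Y$ and $\chi(y)=\frac12(1-e^{-y})$. For $\bj=(j_1,j_2)$, let $j=j_1+j_2$ and $Z^\bj=\chi^{j_2}\pa_y^{j_2}\pa_x^{j_1}$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\T\times\R_+)$, and define
\[
\|f\|_\tau^2=\sum_{\bj}\Big(\frac{\tau^j}{j!^s}\Big)^2\|Z^\bj f\|^2,\qquad \|w\|_{\tau,\nu}=\|w\|_\tau+\sn\,\|\rot w\|_\tau ,
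\]
with $\rot w=\pa_xw_2-\pa_yw_1$. The corresponding $L^2$ norms in time are denoted by $\|\cdot\|_{2;\tau}$ and $\|\cdot\|_{2;\tau,\nu}$. The space $H^1_{0,\sigma}$ consists of the divergence-free fields in $H^1_0$.

\begin{theorem}[Nonlinear stability]\label{thm.nl}
Let $v$ satisfy Assumption \ref{as1} below, and let $\beta>\beta_s$. For every small enough $\tau>0$ there are $T,\delta_0,C>0$, independent of $\nu$, with the following property. If $w_0\in H^1_{0,\sigma}$ and
\[
\delta:=\|w_0\|_{\tau,\nu}+\|r\|_{2;\tau}\le\delta_0\nu^\beta ,
\]
then \eqref{pns} has a unique solution $w\in C([0,T];H^1_{0,\sigma})$, and
\[
\sup_{0\le t\le T}\big(\|w(t)\|_{\tau/6,\nu}+\nu^{\frac14}\|w(t)\|_{L^\infty}\big)\le C\delta .
\]
\end{theorem}

\begin{assume}\label{as1}
There are constants $T_*>0$, $A\ge1$, $C_n$ and $\gamma_0\in[0,\frac1s)$, independent of $\nu$, such that the following holds on $[0,T_*]$ for all $\bl$.

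\noindent{\rm(i) Conormal bounds.} $\na\cdot v=0$, $v|_{y=0}=0$, and $|Z^\bl v_1|+\chi^{-1}|Z^\bl v_2|\le A^{l+1}l!^s$.

\noindent{\rm(ii) Structure.} $v_1=-Q(t,x,Y)+R(t,x,y)$, where, for $i\le1$ and $n'\le n$,
\[
\jY^n\big|Y^{l_2}\pa_Y^{l_2}\pa_x^{l_1}\pa_t^i\pa_Y^{n'}Q\big|\le C_nA^ll!^s,\qquad |Z^\bl\pa_yR|\le A^{l+1}l!^s\chi^{-\gamma_0}.
\]
{\rm(iii) Concavity of the layer $-Q$.} $\pa_Y^2Q\ge0$.
\end{assume}

In \cite{GMM2} the vorticity of $w_0$ is measured without the factor $\sn$, that is, in the norm $\|\cdot\|_{\tau,1}$. With this norm the threshold improves by a further $\nu^{1/4}$, provided $v$ has a smooth outer part.

\begin{assume}\label{as2}
$v=v^E+v^B$, where both fields are divergence-free and
\begin{gather*}
|Z^\bl(v_1^E,\na v^E,\na^2v^E)|+\chi^{-1}|Z^\bl v_2^E|\le A^{l+1}l!^s,\\
|Z^\bl v_1^B|+\chi^{-1}|Z^\bl v_2^B|\le A^{l+1}l!^s\,\frac{\sn}{\chi+\sn}.
\end{gather*}
\end{assume}

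\begin{theorem}[Perturbations at the outer scale]\label{thm.euler}
Let $v$ satisfy Assumptions \ref{as1} and \ref{as2}, and let $\beta>\beta_s$. For every small enough $\tau>0$ there are $\tau',T,\delta_0,C>0$, independent of $\nu$, such that if $w_0\in H^1_{0,\sigma}$, $r=r^E+r^B$ and
\[
\delta:=\|w_0\|_{\tau,1}+\|r^E\|_{2;\tau,1}+\nu^{-\frac14}\|r^B\|_{2;\tau}\le\delta_0\nu^{\beta-\frac14},
\]
then the solution of \eqref{pns} satisfies $\sup_{t\le T}\big(\|w(t)\|_{\tau',\nu}+\|w(t)\|_{L^\infty}\big)\le C\delta$.
\end{theorem}

For $s=\frac32$, the exponents $\frac94$ and $\frac{11}4$ of \cite{GMM2} are thus replaced by any numbers larger than $\frac16$ and $\frac5{12}$, respectively. Neither theorem extends to $\beta<\beta_s$.

\begin{theorem}[Optimality]\label{thm.opt}
Let $v=0$, $\beta<\beta_s$ and $\tau,\tau',T>0$. In each of the cases
\[
\text{\rm(a)}\ \ r=0,\ \ \|w_0\|_{\tau,\nu}\le\nu^\beta,\qquad\qquad \text{\rm(b)}\ \ w_0=0,\ \ \|r\|_{2;\tau,1}\le\nu^{\beta-\frac14},
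\]
there are a sequence $\nu\to0$ and data for which $\sup_{t\le T}\|w(t)\|_{\tau',\nu}\to\infty$.
\end{theorem}

\begin{remark}[Link with Prandtl expansions and with \cite{GMM2}]
Consider \eqref{prandtl} with conormally Gevrey profiles and rapidly decreasing correctors. Take $Q=-V_1^{bl,0}$ and $v^E=U^{E,0}$. Both assumptions then hold, with $\gamma_0=0$, as soon as $\pa_Y^2V^{bl,0}_1\le0$. The monotonicity condition of \cite{GMM2} forces this same sign when $\nu\to0$. Strict concavity is not required, and the bounds of \cite{GMM2} on the derivatives of $\pa_Y^2V_1$ in terms of its square root are not assumed.

The two sets of hypotheses are not nested, however. Those of \cite{GMM2} allow slower decay and less smoothness in $Y$, and the norms there stop at $\nu^{-1/2}$ derivatives. The norms of \cite{GMM1,CWZ} ask for Gevrey regularity in $x$ only, so we do not answer the question of \cite{CWZ} in their spaces.
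\end{remark}

\begin{remark}[What is left open]
We do not decide the endpoint $\beta=\beta_s$. Theorem \ref{thm.opt} shows optimality within the class of admissible $v$, not for each individual $v$. For Theorem \ref{thm.euler}, the counterexample uses the force $r^E$.
\end{remark}

The core of the paper is the following linear result, of which Proposition \ref{prop.lin} is a more flexible version.

\begin{theorem}[Linear stability]\label{thm.lin}
Let $u=v$ satisfy Assumption \ref{as1}. For every small enough $\tau$ there are $T,C>0$, independent of $\nu$, such that the solution of \eqref{ps} satisfies
\[
\sup_{t\le T}\|w(t)\|_{\tau/6,\nu}\le C\big(\|w_0\|_{\tau,\nu}+\|F\|_{2;\tau}\big).
\]
\end{theorem}

\section{General strategy}

This section is informal and is not used in the proofs. An unstable shear layer of amplitude $\delta$ and thickness $\sn$ amplifies the frequency $\nu^{-1/2}$ at the rate $\delta\nu^{-1/2}$. The Gevrey class $s$ tolerates the rate $\nu^{-1/(2s)}$. The two agree when $\delta=\nu^{\beta_s-1/4}$, and the $L^2$ norm of the layer is then $\nu^{\beta_s}$. To reach this threshold, we must show that a concavity defect of size $\delta$ produces a growth rate essentially \emph{linear} in $\delta$. The weighted vorticity estimate of \cite{GMM2} only gives $\sqrt\delta$.

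We split the vorticity of a solution to \eqref{ps} as $\omega=\omega^Q+\omega^R+\omega^b$.

\medskip\noindent{\bf The concave layer.} The part $\omega^Q$ is driven by the layer and vanishes on the wall. We borrow from \cite{GMM2} this artificial boundary condition (see also \cite{CWZ}) and the regularization $\pa_y^2Q+\rho_j$ of the weight $\pa_y^2Q$, whose use goes back to \cite{GreH}. Instead of the cancellation used there, we use Arnold's energy-Casimir combination \cite{Ar}: the kinetic energy of $w$ plus $\int Q|\omega^Q|^2/\pa_y^2Q$. What remains is $\int Qw_2(\omega^b+\omega^R)$.

\medskip\noindent{\bf The wall.} The part $\omega^b$ restores the no-slip condition and lives in a thin sublayer. We bound it by an energy estimate with weight $y$. This requires no time regularity of the slip velocity, and no iteration.

\medskip\noindent{\bf The non-concave remainder.} The part $\omega^R$ is driven by $R$. The shear mixes it, so its contribution decays like $1/t$. We capture this with the vector field $\pa_y-t\,\pa_yQ\,\pa_x$, as is done for inviscid damping and mixing in \cite{WZZ,CZ}. Mixing is weak where $\pa_yQ$ is small. But by convexity the factor $Q$ supplied by Arnold's functional is then almost as small.

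\medskip
The linear estimate is stable under perturbations of the background of size $\nu^\beta$, so a Newton scheme gives the nonlinear result.

\section{Gevrey estimates for transport-diffusion}\label{sec.tools}

\subsection{Notation and product rules}

Fix $\gamma\in[\frac12,\frac1s)$ with $\gamma\ge\gamma_0$, and set
\[
\sigma=\frac{1-s\gamma}8,\qquad d=\chi+\sn,\qquad \varpi=(\chi d)^{\frac12},\qquad \vartheta=(d/\chi)^{\frac12}.
\]
Let $K\ge\max(1,1/T_*)$ and $T=1/K$. Given a radius $\tau$, put
\[
\tau(t)=\tau e^{-Kt},\qquad c_j=\frac{\tau(t)^j}{j!^s},\qquad f_\bj=e^{-Kt}c_jZ^\bj f,\qquad f_j=f_{(j,0)} .
\]
We write $J=1+j$ and $k=J^s$, so that $k\le J^{3/2}$ and $k^\gamma=J^{1-8\sigma}$.

A \emph{weight} is a sequence $m=(m_j)$ of positive functions such that $m_j\le C(1+|j-j'|)^{20}m_{j'}$ for all $j,j'$. We set
\[
[m;f]=\Big(\sum_\bj\|m_jf_\bj\|^2\Big)^{\frac12},\qquad [m;f]'=\Big(\sum_j\|m_jf_j\|^2\Big)^{\frac12}.
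\]
A subscript $2$ denotes the $L^2(0,T)$ norm of these quantities. We write $g\preceq G$ if $c_l|Z^\bl g|\le C(1+l)^{-50}G$ for all $\bl$. This relation is stable under products.

Constants in $\ls$ and $\preceq$ never depend on $\nu$, $K$ or $j$. They are uniform for $\tau$ in compact subsets of $(0,1]$. We first choose $\tau$ small, and then $K$ large.

By definition,
\begin{equation}\label{shift}
\pa_xf_\bj=\frac{k}{\tau(t)}f_{\bj+e_1},\qquad \chi(\pa_yf)_\bj=\frac k{\tau(t)}f_{\bj+e_2}.
\end{equation}
Hence $[m;\pa_xf]+[\chi m;\pa_yf]\ls[km;f]$.

\begin{lemma}\label{lem.prod}
Let $g\preceq G$ and $n\in\{0,1,2\}$. In the Leibniz expansion of $(gf)_\bj$, the terms with at least $n$ derivatives on $g$ contribute at most $C[J^{n(1-s)}mG;f]$ to $[m;gf]$. The same holds for $[\,\cdot\,;\cdot\,]'$.
\end{lemma}
\begin{proof}
We have $c_j\binom\bj\bl\le\binom jl^{1-s}c_lc_{j-l}$, and $\binom jl\ge(j/l)^n$ for $n\le l\le j$. Replace $m_j$ by $m_{j-l}$ at the cost of a power of $1+l$, and apply Young's inequality on $\mathbb N^2$.
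\end{proof}

\begin{lemma}\label{lem.div}
Let $\na\cdot w=0$ and $w_2|_{y=0}=0$. For any weight $m$,
\begin{equation}\label{rec}
[m;w]\ls[m;w]'+[k^{-1}\chi m;\rot w].
\end{equation}
If $m$ is nonincreasing in $y$, then
\begin{equation}\label{hardy}
[m/\chi;w_2]\ls[km;w],\qquad [m\chi^{-\gamma};w_2]\ls[k^\gamma m;w].
\end{equation}
\end{lemma}
\begin{proof}
For $j_2\ge1$, \eqref{shift} gives
\begin{equation}\label{alg}
w_{2,\bj}=-\chi w_{1,\bj-e_2+e_1},\qquad w_{1,\bj}=\chi w_{2,\bj-e_2+e_1}-\tau(t)j^{-s}\chi(\rot w)_{\bj-e_2}.
\end{equation}
Since $\chi\le\frac12$, we get \eqref{rec}. For $j_2\ge1$, the first bound in \eqref{hardy} also follows from \eqref{alg}. For $j_2=0$ it follows from $m|w_{2,j}|\le\int_0^ym|\pa_xw_{1,j}|$, Hardy's inequality and $1/\chi\ls1+1/y$. The second bound then follows from $\chi^{-\gamma}\le k^\gamma+k^{\gamma-1}\chi^{-1}$.
\end{proof}

\begin{lemma}\label{lem.point}
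Let $w$ be as in Lemma \ref{lem.div}, with $\|w(t)\|_{\tau_1(t),\nu}\le\delta$ for some $\tau_1>\tau$. Up to a factor $C(\tau_1-\tau)^{-C}$,
\[
w_1\preceq\nu^{-\frac14}\delta,\qquad w_2\preceq\nu^{-\frac14}\delta\chi,\qquad \pa_yw\preceq\delta\min\big(\nu^{-\frac12}\chi^{-\frac12},\chi^{-\frac32}\big)\le\delta\nu^{\frac\gamma2-\frac34}\chi^{-\gamma},
\]
with any fixed exponent in place of $50$. Up to the same factor, $\|w\cdot\na f\|_{\tau(t)}\ls\nu^{-\frac14}\delta\|f\|_{\tau_1(t)}$.
\end{lemma}
\begin{proof}
Lowering the radius pays for any power of $J$. Since $\pa_yw=(\pa_xw_2-\rot w,-\pa_xw_1)$, the functions $(\pa_yw)_\bl$ are $O(\nu^{-1/2}\delta)$ in $L^2$, and by \eqref{shift} so are $\pa_yw_\bl$. We use Sobolev's embedding in $x$ and the one-dimensional inequalities
\[
\sup|f|^2\le2\|f\|\|f'\|,\qquad \sup\chi|f|^2\ls\|f\|(\|f\|+\|\chi f'\|).
\]
The first gives $w\preceq\nu^{-1/4}\delta$, and then the bound on $w_2$ because $\pa_yw_2=-\pa_xw_1$. The second, applied to $(\pa_yw)_\bl$ and to $\chi(\pa_yw)_\bl$, gives the two bounds on $\pa_yw$. The last claim follows from Lemma \ref{lem.prod} and \eqref{shift}.
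\end{proof}

\subsection{The weighted estimate}

Let $\na\cdot u=0$, $u_1\preceq1$, $u_2\preceq\chi$, and $\cL=\pa_t+u\cdot\na-\nu\Delta$. A weight is \emph{admissible} if
\[
|(\pa_t+u\cdot\na)m|\ls Jm,\qquad |\na m|\ls\big(\sqrt{J/\nu}+1/y\big)m .
\]
It is \emph{regular} if the term $1/y$ can be omitted.

\begin{lemma}\label{lem.T}
Let $m$ be admissible. For $\tau$ small and $K$ large,
\begin{equation}\label{T}
\frac12\frac d{dt}[m;f]^2+\frac K2[J^{\frac12}m;f]^2+\frac\nu2[m;\na f]^2\le\sum_\bj\langle m_j^2(\cL f)_\bj,f_\bj\rangle+C\nu\big([m/y;f]'\big)^2 .
\end{equation}
The last term can be dropped if $f|_{y=0}=0$ and $m$ is either regular or equal to $\varpi$ times a function of $(t,j)$. All sums may be restricted to $j\le n$. If $\nu=0$, \eqref{T} holds for $m=1$ with no boundary condition.
\end{lemma}
\begin{proof}
We have
\[
(\cL f)_\bj=(\pa_t+KJ+u\cdot\na)f_\bj-j_2\frac{\chi'}\chi u_2f_\bj+\mathcal C_\bj-\nu(\Delta f)_\bj,
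\]
where $\mathcal C_\bj$ collects the terms with derivatives on $u$. By \eqref{shift}, $\mathcal C_\bj$ involves only $f_{\bj'}$ with $j'\le j$. By Lemma \ref{lem.prod}, $\sum\|J^{-1/2}m\,\mathcal C_\bj\|^2\ls[J^{1/2}m;f]^2$. After testing with $m^2f_\bj$, all the inviscid errors are therefore $O([J^{1/2}m;f]^2)$, and they are absorbed for $K$ large. Next,
\[
-\langle(\Delta f)_\bj,m^2f_\bj\rangle=\|m(\na f)_\bj\|^2+2\langle m\na m\cdot(\na f)_\bj,f_\bj\rangle+2j_2\Big\langle m^2\frac{\chi'}\chi(\pa_yf)_\bj,f_\bj\Big\rangle .
\]
There is no boundary term when $f_\bj$ vanishes on the wall or $mf_\bj/y\in L^2$. The part $\sqrt{J/\nu}\,m$ of $|\na m|$ is absorbed by Young's inequality.

For $j_2\ge1$, we have $f_\bj/\chi=\tau(t)j^{-s}(\pa_yf)_{\bj-e_2}$. The remaining errors then add up to at most $C\tau\nu[m;\na f]^2$, with $C$ independent of $\tau$. They are absorbed for $\tau$ small.

For $j_2=0$, the part $m/y$ of $|\na m|$ gives the last term of \eqref{T}. If instead $m=\varpi$ and $f$ vanishes on the wall, we use $(\varpi^2)''\le\chi'$ and $\sn\chi\le\varpi^2$:
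\[
-\nu\int(\varpi^2)'f_j\pa_yf_j\le\frac\nu2\int\chi'f_j^2=-\nu\int\chi f_j\pa_yf_j\le\sn\,\|\varpi f_j\|\|\varpi\pa_yf_j\| .
\]
This is absorbed as well.
\end{proof}

\section{Energy and vorticity estimates under artificial boundary condition}\label{sec.casimir}

In Sections \ref{sec.casimir} to \ref{sec.full}, $w$ solves \eqref{ps}. The field $u$ is divergence-free and vanishes on the wall. We assume $u_1=-Q+R$, with $Q$ as in Assumption \ref{as1}, and
\begin{equation}\label{back}
c_l\big(|Z^\bl u_1|+\chi^{-1}|Z^\bl u_2|+\chi^\gamma|Z^\bl\pa_yR|\big)\le M(1+l)^{-100}
\end{equation}
at some radius $\tau_1\le1/(2A)$. We also assume $\|w_0\|_{\tau_1,\nu}+\|F\|_{2;\tau_1(t)}<\infty$. We work at a radius $\tau<\tau_1$. By Appendix \ref{app.reg}, all the norms below are then finite. Constants may depend on $M$.

Write $\rot u=\pa_yQ+\Omega$, where $\Omega=\pa_xu_2-\pa_yR$. Let $a=\pa_y^2Q\ge0$. By \eqref{back} and \eqref{shift},
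\begin{equation}\label{Omega}
\pa_x^{n'}\pa_y^n\Omega\preceq\chi^{-\gamma-n}\qquad(n+n'\le2).
\end{equation}
Let $\psi=\int_0^yw_1$. Then $w=(\pa_y\psi,-\pa_x\psi)$ and $\omega:=\rot w=-\Delta\psi$. We define $\omega^Q$ and $\omega^R$ by
\begin{align*}
\cL\omega^Q&=-aw_2-w_1\pa_x\pa_yQ+\rot F,&\omega^Q|_{y=0}&=0,&\omega^Q|_{t=0}&=\rot w_0,\\
\cL\omega^R&=S:=-w\cdot\na\Omega,&\omega^R|_{y=0}&=0,&\omega^R|_{t=0}&=0 .
\end{align*}
Then $\omega^b=\omega-\omega^Q-\omega^R$ satisfies $\cL\omega^b=0$ and $\omega^b|_{t=0}=0$.

\subsection{The energy-Casimir inequality}

Set
\[
\ve=J^{1-s}+\sn,\qquad q=Q+\ve,\qquad \rho=\frac{\ve^2}{(\chi+\sn\,\ve)^2},\qquad \xi=\Big(\frac q{a+\rho}\Big)^{\frac12}.
\]
Note that $\ve\le2$ and $\ve^{-2}\le J$.

\begin{lemma}\label{lem.xi}
$\xi$ is a regular weight, and
\[
J^{-\frac14}d+J^{-\sigma}\varpi\ls\xi\ls\ve^{-1}d,\qquad \xi\big(a+|\pa_xa|+\chi|\pa_ya|+\ve^{-1}\rho\big)\ls\chi^{-1}.
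\]
\end{lemma}
\begin{proof}
The ratios $\xi_j/\xi_{j'}$ are controlled by those of $\ve$. Write $D_t=\pa_t+u\cdot\na$. We have $|D_tq|+\sn|\na q|\ls1\le q/\ve$ and $|D_t\rho|+\sn\,\ve|\na\rho|\ls\rho$. Since $\sqrt\rho\gtrsim\ve/(y+\sn)$, we also have $|D_ta|\ls(y+\sn)^{-2}\ls\ve^{-2}\rho$.

For $y\le\sn\,\ve$, $\sn|\na a|\ls\nu^{-1}\ls\rho$. For $y\ge\sn\,\ve$, \eqref{glaeser} gives $\sn|\na a|\ls\ve^{-1}(a+\sqrt{a\rho})$. Hence $\xi$ is regular.

The upper bounds follow from $\xi\ls\min(a^{-1/2},\rho^{-1/2})$ and \eqref{glaeser}. For the lower bounds, $a+\rho\ls d^{-2}$ gives $\xi^2\gtrsim\ve d^2$. Moreover $a/q\ls q^{-\sigma}d^{-2}$ by \eqref{LK}, and $\rho/q\le\rho/\ve\le2\varpi^{-2}$.
\end{proof}

We introduce
\begin{gather*}
D^2=K\big([J^{\frac12};w]_2'\big)^2+\nu\big([1;\na w]_2'\big)^2+K[J^{\frac12}\xi;\omega^Q]_2^2+\nu[\xi;\na\omega^Q]_2^2,\\
D_0=[J^2;w_0]+\sn[J;\rot w_0]+[J^3;F]_2,\qquad \cI_\bullet=\sum_j\int_0^T|\langle Qw_{2,j},\omega^\bullet_j\rangle|\,dt\quad(\bullet=b,R).
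\end{gather*}

\begin{proposition}\label{prop.cas}
For $K$ large,
\[
D^2\ls D_0^2+\cI_b+\cI_R+D\Big(K^{-\frac12}[J^{\frac12};w]_2+[J^{\frac12}\chi;\omega^b+\omega^R]_2\Big).
\]
\end{proposition}
\begin{proof}
\emph{Energy.} Apply $e^{-Kt}c_j\pa_x^j$ to \eqref{ps} and test with $w_j$. The transport commutator is treated as in Lemma \ref{lem.T}. In $w\cdot\na u$, we have $\pa_xu\preceq1$ and $\pa_yu_2\preceq1$. Since $\pa_yR\preceq\chi^{-\gamma}$ and $\pa_yQ\preceq1/\chi$, Lemma \ref{lem.prod} and \eqref{hardy} control $w_2\pa_yR$ and the terms of $(w_2\pa_yQ)_j$ with derivatives on $\pa_yQ$. For the last remaining term, integration by parts gives
\[
\langle w_{2,j}\pa_yQ,w_{1,j}\rangle=\langle Qw_{2,j},\omega_j\rangle-\frac12\int\pa_xQ\,(w_{1,j}^2-w_{2,j}^2).
\]
The same identity with $Q$ replaced by $1$ gives $\langle w_{2,j},\omega_j\rangle=0$, so $Q$ can be replaced by $q$ in the first term on the right. Hence
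\begin{multline}\label{energy}
\frac12\frac d{dt}\big([1;w]'\big)^2+K\big([J^{\frac12};w]'\big)^2+\nu\big([1;\na w]'\big)^2\\
\le\sum_j\langle qw_{2,j},\omega_j\rangle+C\big([J^{\frac12};w]+[1;F]\big)[J^{\frac12};w]'.
\end{multline}

\emph{Casimir.} Apply Lemma \ref{lem.T} to $\omega^Q$ with $m=\xi$. The following parts of the source contribute $O([J^{1/2};w]\,[J^{1/2}\xi;\omega^Q])$, by Lemmas \ref{lem.prod}, \ref{lem.div} and \ref{lem.xi}:
\begin{itemize}
\item the term $w_1\pa_x\pa_yQ$, because $\pa_x\pa_yQ\preceq1/d$ and $\xi/d\ls J^{1/2}$;
\item the terms of $(aw_2)_\bj$ with one derivative on $a$, which carry a factor $J^{1-s}$, because $\xi(|\pa_xa|+\chi|\pa_ya|)\ls1/\chi$;
\item those with at least two derivatives on $a$, because $a\preceq d^{-2}$ and $J^{2-2s}\xi d^{-2}\ls J^{1-s}/\chi$;
\item the terms $aw_{2,\bj}$ with $j_2\ge1$, by \eqref{alg} and $\xi a\chi\ls1$.
\end{itemize}
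For the force, \eqref{shift} gives $|(\rot F)_\bj|\ls k\chi^{-1}(|F_{\bj+e_1}|+|F_{\bj+e_2}|)$. We also have $\xi^2/\chi\ls J(\chi+\nu/\chi)$. By Hardy's inequality and $d\ls J^{1/4}\xi$, the force contributes $O([J^3;F]_2D)$ after integration in time. The initial term satisfies $[\xi;\rot w_0]\ls D_0$.

There remain the terms
\[
-\langle\xi^2aw_{2,j},\omega_j^Q\rangle=-\langle qw_{2,j},\omega_j^Q\rangle+\langle\xi\rho\,w_{2,j},\xi\omega^Q_j\rangle .
\]
Hardy's inequality gives $\|w_{2,j}/\chi\|\ls\|\pa_xw_j\|+\|w_j\|$. We use \eqref{shift} for the part $J^{1-s}$ of $\ve$, and the dissipation for the part $\sn$. This yields
\begin{equation}\label{epsw}
[J^{-\frac12}\ve/\chi;w_2]_2'\ls D .
\end{equation}
So the terms containing $\rho$ contribute $O(K^{-1/2}D^2)$.

Adding \eqref{energy}, we are left with $\sum_j\langle(Q+\ve)w_{2,j},\omega^b_j+\omega_j^R\rangle$. The part with $Q$ is bounded by $\cI_b+\cI_R$, and the part with $\ve$ by means of \eqref{epsw}.
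\end{proof}

\subsection{The part driven by the remainder}

Set
\[
\cM(t)=[J^{\frac12-2\sigma}\vartheta;w],\qquad \cM_2=\|\cM\|_{L^2(0,T)},\qquad h=J^{6\sigma-\frac12}\varpi,\qquad \tilde h=\frac{\chi h}{1+k\chi}.
\]

\begin{lemma}\label{lem.R}
We have $[h;S]+[\tilde h;\pa_yS]\ls\cM(t)$, and
\begin{equation}\label{omR}
K[J^{\frac12+6\sigma}\varpi;\omega^R]_2+\sqrt{K\nu}\,[J^{6\sigma}\varpi;\na\omega^R]_2\ls\cM_2 .
\end{equation}
\end{lemma}
\begin{proof}
Recall that $\varpi=\chi\vartheta$ and that $\vartheta$ is decreasing. By \eqref{Omega}, Lemma \ref{lem.prod} and \eqref{hardy},
\[
[h;S]\ls[J^{6\sigma-\frac12}\vartheta;w_1]+[J^{6\sigma-\frac12}\vartheta\chi^{-\gamma};w_2]\ls[J^{6\sigma-\frac12}k^\gamma\vartheta;w]=\cM(t).
\]
The same bound holds for $[\tilde h;w\cdot\na\pa_y\Omega]$. For $\pa_yw\cdot\na\Omega$, use $\pa_yw_2=-\pa_xw_1$, \eqref{shift} and
\begin{equation}\label{kchi}
\frac{k\chi^{1-\gamma}}{1+k\chi}\le k^\gamma .
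\end{equation}
Finally, \eqref{omR} is Lemma \ref{lem.T} with $m=J^{1/2}h$.
\end{proof}

\section{Control of the boundary corrector}\label{sec.bc}

\subsection{Stokes estimate}

In the next lemma, norms are taken in $L^2$ of time and space.

\begin{lemma}\label{lem.stokes}
Let $\lambda>0$, $(\pa_t+\lambda-\nu\Delta)g=G$ and $g|_{t=0}=0$, with no boundary condition. Then
\[
\|y^{\frac12}g\|\ls\Big\|\int_0^\infty e^{-|D_x|y}g\,dy\Big\|+(\nu\lambda)^{-\frac12}\|y^{\frac32}G\| ,
\]
provided $(1+y)^{3/2}(g,\na g)\in L^2$.
\end{lemma}
\begin{proof}
Let $\mathcal Tg(y)=\int_y^\infty e^{-|D_x|(y'-y)}g(y')\,dy'$ and $U=\mathcal Tg$. Then $g=(|D_x|-\pa_y)U$ and $(\pa_t+\lambda-\nu\Delta)U=\mathcal TG$. Testing with $yU$ gives
\[
\lambda\|y^{\frac12}U\|^2+\nu\|y^{\frac12}\na U\|^2\le\frac\nu2\big\|U|_{y=0}\big\|^2+\|y^{\frac12}\mathcal TG\|\,\|y^{\frac12}U\| .
\]
By Hardy's inequality, $\|y^{1/2}\mathcal TG\|\le\|y^{3/2}G\|$.
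\end{proof}

We also need two one-dimensional inequalities. For $0<L\le1$,
\begin{gather}
\nu^{\frac14}\int_0^\infty\jY^{-3}\|f\|_{L^2_x}\,dy\ls\log(e/L)\|\varpi f\|+L\sn\,\|\varpi\pa_yf\|,\label{L1}\\
\|\vartheta f\|\ls\log(e/L)\big(\|f\|+\|\varpi\pa_yf\|\big)+\sqrt{L\nu}\,\|\pa_yf\|\qquad\text{if }f|_{y=0}=0.\label{morrey}
\end{gather}
Both rely on $\varpi^2\gtrsim\nu Y/\jY$. For \eqref{L1}, use the Cauchy-Schwarz inequality on $Y\ge L$. On the rest, use
\[
\int_0^{y_0}\|f\|_{L^2_x}\le y_0\|f(y_0)\|_{L^2_x}+\int_0^{y_0}y\|\pa_yf\|_{L^2_x},
\]
averaged over $y_0\in[L\sn,2L\sn]$. For \eqref{morrey}, note that $\vartheta^2\ls1+Y^{-1}1_{Y\le1}$. On $L\le Y\le1$, compare $f(y)$ with its values on $1\le Y\le2$ to get
\[
\sn\,\|f(y)\|^2_{L^2_x}\ls\|f\|^2+\log(2/Y)\|\varpi\pa_yf\|^2 .
\]
On $Y\le L$, use $\|f(y)\|_{L^2_x}^2\le y\|\pa_yf\|^2$.

\subsection{Estimate of the sublayer}

\begin{proposition}\label{prop.bc}
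Let $D_1=D+K^{-1/2}\cM_2$. For $K$ large,
\[
\cI_b\ls K^{-\frac12}D_1^2,\qquad [J^{\frac12-\sigma}\varpi;\omega^b]_2+K^{\frac14}[J^{\frac12}\chi;\omega^b]_2\ls D_1 .
\]
\end{proposition}
\begin{proof}
Set
\[
p=q^\sigma\jY^{-3},\quad \lambda=KJ,\quad \ell=\sqrt{\nu/\lambda},\quad z=y/\ell,\quad \pi=J^{\frac12}\nu^{\frac14}y^{\frac12}p,\quad \cB=[\pi;\omega^b]_2'.
\]
Since $q\ge\ve$, the weight $p$ is regular and $|\pa_tp|+\nu|\Delta p|\ls Jp$. The rapid decay of $Q$ gives $Q\ls p^2$. We also have
\begin{equation}\label{pder}
\sn|\na p|+\nu|\Delta p|\ls\jY^{-3}.
\end{equation}
For the $y$-derivatives this follows from \eqref{LK}, and for the $x$-derivatives from $q\ge\sn$.

\emph{Step 1: localization.} Lemma \ref{lem.T} with $m=\lambda^{-1/2}\pi z^n$, for $n=1$ and then $n=2$, gives
\begin{equation}\label{loc}
[\pi z^n;\omega^b]_2+[\pi z^n\ell;\na\omega^b]_2\ls[\pi z^{n-1};\omega^b]_2'\ls\cB .
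\end{equation}

\emph{Step 2: the no-slip condition.} Let $\phi_j=p\psi_j$. Then $-\Delta\phi_j=g_j+\tilde g_j$, where
\[
g_j=p\,\omega_j^b,\qquad \tilde g_j=p\,\omega_j^Q+p\,\omega_j^R-2\na p\cdot\na\psi_j-\psi_j\Delta p .
\]
Let $H_j=\int_0^\infty\|\tilde g_j\|_{L^2_x}dy$. Both $\phi_j$ and $\pa_y\phi_j$ vanish on the wall, so $\int_0^\infty e^{-|D_x|y}\Delta\phi_j\,dy=0$. Therefore $\|\int_0^\infty e^{-|D_x|y}g_j\,dy\|_{L^2_x}\le H_j$.

By \eqref{LK},
\[
p^2\xi^{-2}\ls\jY^{-6}\big(\nu^{-1}+\ve(\chi+\sn\,\ve)^{-2}\big),
\]
and the integral in $y$ of the right side is $O(\nu^{-1/2})$. This bounds the contribution of $\omega^Q$ to $H_j$. For $\omega^R$ we use \eqref{L1} with $L=1/J$. For the last two terms we use \eqref{pder} and $\|\psi_j(y)\|_{L^2_x}\le y^{1/2}\|w_j\|$. Altogether,
\[
\nu^{\frac14}H_j\ls\|\xi\omega_j^Q\|+J^\sigma\|\varpi\omega_j^R\|+J^{-1}\sn\,\|\varpi\pa_y\omega_j^R\|+\|w_j\| .
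\]
With \eqref{omR}, we obtain
\begin{equation}\label{H}
\sum_j\int_0^T\sn\,JH_j^2\,dt\ls D_1^2 .
\end{equation}

\emph{Step 3: bound on $\cB$.} We have $(\pa_t+\lambda-\nu\Delta)g_j=G_j$, with
\[
G_j=-p\,(u\cdot\na\omega^b)_j+(\pa_tp-\nu\Delta p)\,\omega_j^b-2\nu\na p\cdot\na\omega_j^b .
\]
Since $u$ vanishes on the wall, $u_1\preceq Y+y^{1-\gamma}$ and $u_2\preceq y$. Moreover
\[
Y=\lambda^{-\frac12}z,\qquad y^{1-\gamma}\le k^\gamma(k^{-1}+y)\le J(k^{-1}+\ell z),\qquad (\nu\lambda)^{-\frac12}y=z/\lambda .
\]
Lemma \ref{lem.stokes}, \eqref{H}, Lemma \ref{lem.prod} and \eqref{shift} now give
\[
\cB\ls D_1+[\lambda^{-\frac32}k\pi z^2;\omega^b]_2+K^{-1}[\pi z;\omega^b]_2+K^{-\frac12}[\pi(z+z^2)\ell;\na\omega^b]_2 .
\]
Since $k\le J^{3/2}$, \eqref{loc} bounds the last three terms by $CK^{-1/2}\cB$. Hence $\cB\ls D_1$.

\emph{Step 4: bound on $\cI_b$.} Let $B_j=\|y^{1/2}(1+z)^2g_j\|$. By \eqref{loc}, $B_j$ satisfies \eqref{H} in place of $H_j$. By the Cauchy-Schwarz inequality,
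\[
\int y^{\frac12}\|g_j\|_{L^2_x}dy\ls\ell^{\frac12}B_j,\qquad \int y\|g_j\|_{L^2_x}dy\ls\ell B_j .
\]
On each Fourier mode in $x$, the Dirichlet Green function is at most $\min(y,y')$. Therefore $\|\phi_j(y)\|_{L^2_x}\ls yH_j+(y\ell)^{1/2}B_j$. Since $|Qw_{2,j}|\ls kp\,|\phi_{j+1}|$ by \eqref{shift},
\[
|\langle Qw_{2,j},\omega_j^b\rangle|\ls k\ell\,(H_{j+1}+B_{j+1})B_j,\qquad k\ell\le K^{-\frac12}\sn\,J .
\]
Summing and integrating gives the bound on $\cI_b$.

\emph{Step 5: the other bounds.} Apply Lemma \ref{lem.T} with $m=J^{1/2-\sigma}\nu^{-1/4}\chi^{3/2}$. On $Y\le1$ we have $p\gtrsim J^{-\sigma}$, hence $\sn\,m/y\ls\pi$. On $Y\ge1$ we have $\sn\,m/y\ls m$. Therefore
\[
K^{\frac12}[J^{\frac12}m;\omega^b]_2+\sn[m;\na\omega^b]_2\ls\cB\ls D_1 .
\]
On $Y\ge1$, $J^{1/2-\sigma}\varpi\ls m$. On $Y\le1$, we use $J^{1/2-\sigma}\varpi\ls\pi$ when $j_2=0$. When $j_2\ge1$, \eqref{shift} gives there $J^{1/2-\sigma}\varpi|\omega_\bj^b|\ls\sn\,m|(\pa_y\omega^b)_{\bj-e_2}|$. This bounds $[J^{1/2-\sigma}\varpi;\omega^b]_2$. Finally,
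\[
[J^{\frac12}\chi;\omega^b]_2^2\le[J^\sigma\varpi;\omega^b]_2\,[J^{\frac12}m;\omega^b]_2\ls K^{-\frac12}D_1^2 .\qedhere
\]
\end{proof}

\section{Mixing estimate}\label{sec.mix}

\begin{proposition}\label{prop.mix}
For $K$ large, $\cI_R\ls K^{-\sigma}\cM_2^2$.
\end{proposition}

By Duhamel's formula, $\omega^R(t)=\int_0^tf(t;t')\,dt'$, where
\[
\cL f=0\quad(t>t'),\qquad f|_{y=0}=0,\qquad f|_{t=t'}=S(t').
\]
Set $\theta=t-t'$, $b=-\pa_yQ\ge0$, $\Gamma=\pa_y+\theta b\,\pa_x$ and $m=(1+J\theta)h$.

\begin{lemma}\label{lem.vf}
For $t\ge t'$, $[m;f]+[\tilde h;\Gamma f]\ls\cM(t')$.
\end{lemma}
\begin{proof}
Time norms are now taken on $(t',T)$. Lemmas \ref{lem.T} and \ref{lem.R} give
\begin{equation}\label{fbound}
\sup_t[m;f]+[J^{\frac12}m;f]_2+\sn[m;\na f]_2\ls\cM(t').
\end{equation}
Since $\pa_yu_1=b+\pa_yR$, the large term $b\,\pa_xf$ cancels in the commutator of $\cL$ and $\Gamma$:
\begin{multline*}
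\cL\Gamma f=-\pa_yR\,\pa_xf-\pa_yu_2\,(\Gamma f-\theta b\,\pa_xf)\\
+\theta\big((\cL b)\pa_xf-b\,\pa_xu\cdot\na f-2\nu\na b\cdot\na\pa_xf\big).
\end{multline*}
The functions $b$, $\cL b$ and $\sn\,\na b$ are all $\preceq1/d$, and $\theta k\le J^{1/2}(1+J\theta)$. For the first term we use \eqref{kchi} and $k^\gamma\le J$. Lemma \ref{lem.prod} and \eqref{shift} then give
\[
[J^{-\frac12}\tilde h;\cL\Gamma f]\ls[\tilde h;\Gamma f]+[J^{\frac12}m;f]+\sn[m;\na f].
\]
The weight $\tilde h$ is admissible, and
\[
\sn[\tilde h/y;\Gamma f]\le\sn[h;\Gamma f]\ls\sn[m;\na f]+[J^{\frac12}m;f].
\]
At $t=t'$ we have $\Gamma f=\pa_yS$. The claim follows from Lemma \ref{lem.T} with the weight $\tilde h$, Lemma \ref{lem.R} and \eqref{fbound}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.mix}]
Let $I_j=\langle Qw_{2,j}(t),f_j(t;t')\rangle$ and $W_j=\sum_{|i-j|\le1}\|\vartheta w_i(t)\|$. By Hardy's inequality as in Lemma \ref{lem.div}, and by \eqref{shift} applied to $\pa_x\psi_{j-1}=-w_{2,j-1}$ when $j\ge1$,
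\begin{equation}\label{W}
\big\|\vartheta\jY^{-1}(\chi^{-1}+k)\psi_j\big\|+\|\vartheta\pa_y\psi_j\|+k^{-1}\|\vartheta w_{2,j}/\chi\|\ls W_j .
\end{equation}
Since $1/\varpi=\vartheta/d$, we get a first bound $|I_j|\ls kW_j\|\varpi f_j\|$.

For a second bound, let $B=Q/(|Q_Y|+J^{1-s})$, so that $Q=B(\sn\,b+J^{1-s})$. By \eqref{LK},
\[
|B|+|\pa_YB|\ls J^\sigma\jY^{-1}.
\]
We write $w_2=-\pa_x\psi$ and $b\,\pa_xf=\theta^{-1}(\Gamma f-\pa_yf)$, and integrate by parts:
\begin{align*}
I_j={}&\langle\psi_j,f_j\pa_xQ\rangle+J^{1-s}\langle B\psi_j,\pa_xf_j\rangle+\sn\,\langle B\psi_j,\,b\,\pa_xf_j-(b\,\pa_xf)_j\rangle\\
&+\frac{\sn}\theta\Big(\langle B\psi_j,(\Gamma f)_j\rangle+\langle\pa_y(B\psi_j),f_j\rangle\Big).
\end{align*}
In the third term, $\sn\,b\preceq1$, and Lemma \ref{lem.prod} supplies a factor $J^{1-s}$. The second and third terms therefore cost $J^{1-s}k=J\le(1+J\theta)/\theta$, and the first costs less. In the fourth term, we use \eqref{W} and
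\[
\frac{\sn\,(1+k\chi)}{\chi\varpi}\le\vartheta(\chi^{-1}+k).
\]
The fifth term is bounded by \eqref{W} as well. Since $J^\sigma\varpi=J^{1/2-5\sigma}h$, the two bounds combine into
\[
|I_j|\ls\min(k,\theta^{-1})\,J^{\frac12-5\sigma}W_j\,n_j,\qquad\text{where}\quad\Big(\sum_jn_j^2\Big)^{\frac12}\ls[m;f]+[\tilde h;\Gamma f].
\]
Now $\min(k,\theta^{-1})\le J^{3\sigma/2}\theta^{\sigma-1}$. By Lemma \ref{lem.vf}, $\sum_j|I_j|\ls\theta^{\sigma-1}\cM(t)\cM(t')$. Young's inequality in time concludes the proof, because $\int_0^T\theta^{\sigma-1}d\theta\ls K^{-\sigma}$.
\end{proof}

\section{Full estimate for the linearization}\label{sec.full}

Write $\tn w_\tau=\sup_{t\le1/K}\|w(t)\|_{\tau(t),\nu}$.

\begin{proposition}\label{prop.lin}
Given $M$ and a small enough $\bar\tau$, there are $K$ and $C$, independent of $\nu$, with the following property. If $\bar\tau/2\le\tau<\tau_1\le\bar\tau$ and \eqref{back} holds at radius $\tau_1$, then the solution of \eqref{ps} satisfies
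\[
\tn w_\tau\le C(\tau_1-\tau)^{-C}\big(\|w_0\|_{\tau_1,\nu}+\|F\|_{2;\tau_1(t)}\big).
\]
\end{proposition}
\begin{proof}
We first work at the radius $(\tau+\tau_1)/2$. By Lemma \ref{lem.xi}, \eqref{omR} and Proposition \ref{prop.bc}, the total vorticity satisfies
\begin{equation}\label{omtot}
[J^{\frac12-\sigma}\varpi;\omega]_2\ls D_1 .
\end{equation}
Since $w_j$ is divergence-free and vanishes on the wall, integration by parts gives
\[
\|\varpi\na w_j\|^2=\|\varpi\omega_j\|^2+\int(\varpi^2)''w_{2,j}^2\le\|\varpi\omega_j\|^2+\|w_j\|^2 .
\]
By \eqref{morrey} with $L=1/J$, it follows that
\[
[J^{\frac12-2\sigma}\vartheta;w]'\ls[J^{\frac12};w]'+[J^{\frac12-\sigma}\varpi;\omega]'+\sn[1;\na w]' .
\]
Combining this with \eqref{rec} and \eqref{omtot}, we find
\[
\cM_2+[J^{\frac12};w]_2\ls D_1=D+K^{-\frac12}\cM_2 .
\]
For $K$ large, $\cM_2$, $[J^{1/2};w]_2$ and $D_1$ are therefore $O(D)$. Insert \eqref{omR} and Propositions \ref{prop.bc} and \ref{prop.mix} into Proposition \ref{prop.cas}. This gives $D^2\ls D_0^2+K^{-\sigma}D^2$, whence $[J^{1/2};w]_2\ls D\ls D_0$.

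To conclude, apply \eqref{reg} at the radius $\tau$. The powers of $J$ are paid for by the two decreases of the radius.
\end{proof}

A field $v$ as in Assumption \ref{as1} satisfies \eqref{back} at all radii up to $1/(2A)$, with a constant $M_0$ independent of $K$. Since $\tau e^{-1}/2\ge\tau/6$, Theorem \ref{thm.lin} follows.

\section{Nonlinear stability: proof of Theorems \ref{thm.nl} and \ref{thm.euler}}

We choose $\gamma$ so close to $1/s$ that $\frac34-\frac\gamma2\le\beta$.

\begin{proof}[Proof of Theorem \ref{thm.nl}]
Take $K$ from Proposition \ref{prop.lin}, with $M=M_0+1$ and $\bar\tau=\tau$. Let $\tau_n=\frac\tau2(1+2^{-n})$. Let $w^0$ solve \eqref{ps} with $u=v$ and data $(w_0,r)$. For $n\ge1$, let $w^n$ solve \eqref{ps} with
\[
u=v+w^0+\dots+w^{n-1},\qquad F=-w^{n-1}\cdot\na w^{n-1},\qquad w^n|_{t=0}=0 .
\]
Put $\delta^{(n)}=\tn{w^n}_{\tau_{2n+1}}$, so that $\delta^{(0)}\le C\delta$.

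We keep the same $Q$ and add the $w^i_1$ to $R$. By Lemma \ref{lem.point}, $u$ satisfies \eqref{back} at the radius $\tau_{2n}$ as long as
\[
\sum_{i<n}C^{i+1}\nu^{-\beta}\delta^{(i)}\le1 .
\]
In that case, Proposition \ref{prop.lin} and Lemma \ref{lem.point} give
\[
\delta^{(n)}\le C^{n+1}\nu^{-\frac14}\big(\delta^{(n-1)}\big)^2 .
\]
Since $\beta>\frac14$, for $\delta_0$ small an induction yields $\delta^{(n)}\le(2C)^{-n}\delta^{(0)}$, together with the condition on $u$.

The series $w=\sum w^n$ thus converges for $\tn\cdot_{\tau/2}$, and its sum solves \eqref{pns}. The $L^\infty$ bound follows from Lemma \ref{lem.point}. Uniqueness follows from the usual two-dimensional energy estimate, in which $w_2\pa_yv$ is controlled by Hardy's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.euler}]
We construct an approximate solution, using a cut-off near the wall as in \cite{Kato}, and add it to the background. The radius will be lowered finitely many times, and we omit it from the notation.

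\emph{Step 1: the outer flow.} Consider
\[
\pa_tW+v^E\cdot\na W+W\cdot\na v^E+\na P=F,\qquad\na\cdot W=0,\qquad W_2|_{y=0}=0 .
\]
We add the energy estimates for $W_j$ to Lemma \ref{lem.T}, applied to $\rot W$ with $\nu=0$ and $m=1$. Using \eqref{rec}, we get
\[
\sup_t\|W\|_{\cdot,1}\ls\|W(0)\|_{\cdot,1}+\|F\|_{2;\cdot,1}.
\]
The equations for $W_j$ and $\rot W$, with \eqref{rec}, bound $\|\pa_tW\|_{2;\cdot,1}$ in the same way.

For divergence-free fields, $\rot(W\cdot\na W'+W'\cdot\na W)=W\cdot\na\rot W'+W'\cdot\na\rot W$. By Lemma \ref{lem.point} with $\nu=1$, this symmetric bilinear map is bounded for $\|\cdot\|_{\cdot,1}$, with a loss of radius.

Define $W^0=0$, and let $W^{i+1}$ be the solution with data $w_0$ and $F=r^E-W^i\cdot\na W^i$. Then $W^{i+1}-W^i=O(\delta^{i+1})$. Fix $n$ with $n(\beta-\frac14)\ge\frac14$ and set $W=W^n$. Both $W$ and $\pa_tW$ are $O(\delta)$ in the norms above. Moreover, $W$ solves the nonlinear inviscid perturbation equation around $v^E$, with force $r^E$, up to an error $O(\nu^{1/4}\delta)$.

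\emph{Step 2: the corrector.} Let $\Psi=\int_0^yW_1$, $w^c=-(\pa_y,-\pa_x)(e^{-Y}\Psi)$ and $\bar w=W+w^c$. Then $\bar w$ vanishes on the wall. By Lemma \ref{lem.point} with $\nu=1$,
\[
w^c_1\preceq\frac\delta\jY,\qquad w_2^c\preceq\frac{\delta\chi}\jY,\qquad \pa_y\bar w_1\preceq\delta\Big(\chi^{-\frac12}+\frac1{y+\sn}\Big)\ls\delta\nu^{-\frac{1-\gamma}2}\chi^{-\gamma}.
\]
Since $\delta\le\nu^{(1-\gamma)/2}$, the field $v+\bar w$ satisfies Assumption \ref{as1} with the same $Q$ and uniform constants.

Besides the error from Step 1, inserting $\bar w$ in \eqref{pns} with $r=r^E$ leaves
\[
\pa_tw^c+(v+\bar w)\cdot\na w^c+w^c\cdot\na(v+W)+v^B\cdot\na W+W\cdot\na v^B-\nu\Delta\bar w .
\]
We claim that this is $O(\nu^{1/4}\delta)$ in $\|\cdot\|_{2;\cdot}$. Write each transport term as $U_1\pa_x+(U_2/\chi)\chi\pa_y$. The terms containing $w^c$ have a factor $\delta\jY^{-1}$, and $\|\jY^{-1}\|\ls\nu^{1/4}$. Those containing $v^B$ have a factor $\sn/d\ls\jY^{-1}+\sn$. For these we use the $L^\infty$ bounds on $W$ with the first part, and the $L^2$ bounds with the second. Next,
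\[
\nu\pa_y^2\bar w_1=\nu(1-e^{-Y})\pa_y^2W_1+3\sn\,e^{-Y}\pa_yW_1-3e^{-Y}W_1+\nu^{-\frac12}e^{-Y}\Psi .
\]
Since $1-e^{-Y}\preceq\chi/\sn$, the first two terms are $O(\sn\,\delta)$. The last two are $O(\nu^{1/4}\delta)$. The other parts of $\nu\Delta\bar w$ contain at most one normal derivative and are smaller. This proves the claim.

Similarly, $w_0-\bar w(0)=-w^c(0)$ is $O(\nu^{1/4}\delta)$ in $\|\cdot\|_{\cdot,\nu}$. Theorem \ref{thm.nl} now applies to $w-\bar w$, around $v+\bar w$, and gives the result.
\end{proof}

\section{Optimality: proof of Theorem \ref{thm.opt}}

We use a Rayleigh-unstable shear layer as in \cite{Gre}, but with a small amplitude.

\subsection{Spectral preliminaries}

Let $U\in H^1_0(\R_+)$ be real. Let $\mathcal H_n$ be the space of divergence-free fields $e^{inX/2}z(Y)$, with $z\in L^2$, that are tangent to the wall. With $\mathbb P$ the Leray projector and $\mathbb A$ the no-slip Stokes operator, set
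\[
L_\mu=\mu\mathbb A+\mathbb P\,U\pa_X+\mathbb B,\qquad \mathbb Bz=\mathbb P(z_2U'e_1),\qquad\mu\ge0 .
\]
Call $U$ \emph{unstable} if $\zeta_0+L_0$ has a kernel in $\mathcal H_1$ for some $\zeta_0$ with $\Reel\zeta_0>0$.

For $n\ne0$ we have $z_2\in H^1$, so $\mathbb B$ is compact and depends continuously on $U\in H_0^1$. For $\Reel\zeta>0$, the operators $R_\mu=(\zeta+\mu\mathbb A+\mathbb PU\pa_X)^{-1}$ have norm at most $1/\Reel\zeta$. They and their adjoints converge strongly as $\mu\to0$, because the domain of $\mathbb A$ is dense. Hence $R_\mu\mathbb B\to R_0\mathbb B$ and $R_\mu^*\mathbb B^*\to R_0^*\mathbb B^*$ in norm, locally uniformly in $\zeta$. The analytic Fredholm theorem and the maximum principle, applied to $I+R_\mu\mathbb B$, give three facts.
\begin{enumerate}
\item Instability is an open condition in $H^1_0$.
\item If $U$ is unstable, there are $\zeta_\mu\to\zeta_0$ and unit vectors $e_\mu^*\in\ker(\zeta_\mu+L_\mu)^*$ in $\mathcal H_1$. Along a subsequence, $e^*_\mu\to e^*_0\ne0$.
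\item Given $N$, for all but countably many $\lambda>0$ and for small $\mu$, we have $\|(\zeta+L_\mu)^{-1}\|\le C/|\zeta|$ on $\mathcal H_n$ when $\Reel\zeta=\lambda$ and $|n|\le N$.
\end{enumerate}
For the third fact, the case of large $|\zeta|$ follows because $L_\mu-\mu\mathbb A$ is bounded on $\mathcal H_n$, and the case $n=0$ is the heat equation.

Unstable profiles exist. Let $U$ be piecewise linear and supported in $[L,3L]$, with corners at $(Y_i)=(L,L+2,2L,3L)$ and values $0,2,2,0$ there. Let $a_i$ be the jumps of $U'$. Rayleigh's equation $(U-c)(\phi''-\phi/4)=U''\phi$ has a nontrivial solution when $c\notin\R$ is an eigenvalue of the matrix
\[
\Big(U(Y_i)\delta_{ii'}+a_i\big(e^{-|Y_i-Y_{i'}|/2}-e^{-(Y_i+Y_{i'})/2}\big)\Big)_{i,i'} .
\]
As $L\to\infty$, this matrix tends to a block-diagonal one whose first block has eigenvalues $1\pm i/e$. So $U$ is unstable for large $L$.

\subsection{Construction of the data}

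We may assume $\frac14<\beta<\beta_s$. Take $\nu$ with $1/(2\sn)\in\mathbb N$. With $c_0$ small, set
\[
\delta=c_0\nu^{\beta-\frac14},\qquad\mu=\sn/\delta,\qquad\kappa=\nu^{-\frac1{2s}} .
\]
The assumption $\beta<\beta_s$ says exactly that $\mu\kappa\to0$.

In case (a), let $t_0=0$. By the first fact, we can choose an unstable $U\in C_c^\infty(\R_+)$ of Gevrey index less than $s$. Then $\|\delta U(Y)e_1\|_{\tau,\nu}\le\frac12\nu^\beta$.

In case (b), let $t_0=T/2$. For $g\in C_c^\infty(0,t_0)$, let $U^g(t,Y)$ solve the heat equation with zero initial value and boundary value $-g$. The profiles $U^g(t_0)$ are dense in $H^1_0$. Indeed, suppose that an element of $H^{-1}$ with sine transform $\hat\ell$ annihilates them. Then $\int_0^\infty\eta e^{-t\eta^2}\hat\ell(\eta)\,d\eta=0$ for $0<t<t_0$, hence for all $t>0$, and so $\hat\ell=0$. Choose $g$ such that $U=U^g(t_0)$ is unstable. The shear flow $\delta(ge^{-y}+U^g)e_1$ solves \eqref{pns} with $w_0=0$ and $r=\delta(g'-\nu g)e^{-y}e_1$, and $\|r\|_{2;\tau,1}\le\frac12\nu^{\beta-1/4}$.

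In both cases, for $t\ge t_0$ the shear flow is $\delta\tilde Ue_1$ with $\tilde U=e^{(t-t_0)\pa_Y^2}U$. Set $X=x/\sn$ and $\theta=(t-t_0)/\mu$, and write $w=\delta(\tilde Ue_1+z)$. Choose $\varphi\in\mathcal H_1$, with a compactly supported stream function of Gevrey index less than $s$, such that $\langle\varphi,e_0^*\rangle\ne0$. In the original variables, $\|\Reel\varphi\|_{\tau,1}\le e^{C\kappa}$.

In case (a) we take $z(0)=e^{-\Lambda\kappa}\Reel\varphi$. In case (b) we add the force $e^{-\Lambda\kappa}1_{\{0<\theta<1\}}\Reel\varphi$ to the equation of $z$. For $\Lambda$ large and fixed, the data satisfy the required bounds. Apart from this added force,
\[
\pa_\theta z+L_\mu z=\mathcal N:=-\mathbb P\big((\tilde U-U)\pa_Xz+z_2\,\pa_Y(\tilde U-U)e_1+z\cdot\na z\big),
\]
and $z$ is $4\pi$-periodic in $X$. From now on, norms are taken in the variables $(X,Y)$ over one period.

\subsection{Growth of the Gevrey norm}

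Suppose that $\sup_{t\le T}\|w\|_{\tau',\nu}\le1/\nu$ along a subsequence. Then $\|z\|\le\nu^{-C}$. For $n\neq0$, the component of $z$ in $\mathcal H_n$ is bounded in $H^1$ by $\nu^{-C}\exp(-c|n|^{1/s}\kappa)$.

Let $z_{\ne}$ be $z$ minus its mean in $X$, and let $\Pi$ be the projection on $|n|\le N$. Then $z_\ne$ and $\pa_Xz_\ne$ are $O(e^{-c\kappa})$ in $L^\infty$, after decreasing $c$. For $N$ large and fixed, $\|(I-\Pi)z\|\le e^{-2\Lambda\kappa}$.

Fix $\lambda\in(0,\Reel\zeta_0)$ as in the third fact. Let $\Theta=3\Lambda\kappa/\lambda$, so that $\mu\Theta\to0$. Denote by $|\cdot|_\lambda$ the norm of $L^2((0,\Theta),e^{-2\lambda\theta}d\theta;L^2)$. On $(0,\Theta)$ we have $\|\tilde U-U\|_{W^{1,\infty}}=o(1)$. Moreover $z\cdot\na z=z_\ne\cdot\na z+(z-z_\ne)_1\pa_Xz_\ne$. The energy estimate gives $\sqrt\mu\,|\na z|_\lambda\ls|z|_\lambda+e^{-\Lambda\kappa}$. Therefore
\begin{equation}\label{Nsmall}
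|\Pi\mathcal N|_\lambda\le o(1)\big(|z|_\lambda+e^{-\Lambda\kappa}\big).
\end{equation}
Let $\hat z(\zeta)=\int_0^\Theta e^{-\zeta\theta}z\,d\theta$, and define $\hat{\mathcal N}$ likewise. Then
\begin{equation}\label{laplace}
(\zeta+L_\mu)\Pi\hat z=\iota(\zeta)e^{-\Lambda\kappa}\Reel\varphi-e^{-\zeta\Theta}\Pi z(\Theta)+\Pi\hat{\mathcal N},
\end{equation}
where $\iota=1$ in case (a) and $\iota=(1-e^{-\zeta})/\zeta$ in case (b). By the third fact and Plancherel's theorem on the line $\Reel\zeta=\lambda$,
\[
|z|_\lambda\ls e^{-\Lambda\kappa}+|\Pi\mathcal N|_\lambda .
\]
With \eqref{Nsmall}, this gives $|\Pi\mathcal N|_\lambda=o(e^{-\Lambda\kappa})$.

Now take $\zeta=\zeta_\mu$ in \eqref{laplace} and pair with $e_\mu^*$. The left side vanishes. The last two terms are $o(e^{-\Lambda\kappa})$, because $\Reel\zeta_\mu-\lambda$ is bounded from below. Hence $\iota(\zeta_0)\langle\varphi,e_0^*\rangle=0$, which is a contradiction. This proves Theorem \ref{thm.opt}.\qed

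\appendix

\section{Properties of the convex profile}

Since $Q$ is convex and decays, both $Q$ and $-Q_Y$ are nonnegative and nonincreasing. For all $\eta>0$ and $n$,
\begin{equation}\label{LK}
|Q_Y|+Q_{YY}\ls Q^{1-\eta}\jY^{-n},\qquad Q+Q_{YY}\ls|Q_Y|^{1-\eta}\jY^{-n}.
\end{equation}
To bound the derivatives, apply to $g=Q$ and to $g=Q_Y$ the Landau-Kolmogorov inequality on $[Y,\infty)$,
\[
\|g^{(i)}\|_\infty\le C\|g\|_\infty^{1-i/N}\|g^{(N)}\|_\infty^{i/N},
\]
with $N$ large. Then interpolate with the rapid decay. To bound $Q$ itself, write $Q(Y)\le|Q_Y(Y)|^{1-\eta}\int_Y^\infty|Q_Y|^\eta$.

Next, let $g\ge0$ on $[x-L,x+L]$. Taylor's formula gives Glaeser's inequality \cite{Gl} in the form
\[
|g'(x)|\ls g(x)/L+\big(g(x)\sup|g''|\big)^{\frac12}.
\]
We apply it to $Q_{YY}$, in $x$ with $L=\infty$ and in $Y$ with $L=Y/2$. For $a=\nu^{-1}Q_{YY}$ this gives
\begin{equation}\label{glaeser}
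|\pa_xa|+\chi|\pa_ya|\ls\frac{\sqrt a}{y+\sn},\qquad |\pa_ya|\ls\frac ay+\frac{\sqrt a}{\sn\,(y+\sn)} .
\end{equation}

\section{Parabolic regularity}\label{app.reg}

We work in the setting of Section \ref{sec.casimir}. For fixed $\nu$, classical linear theory gives a solution $w\in C([0,T];H^1_{0,\sigma})\cap L^2(0,T;H^2)$ of \eqref{ps}, with conormal derivatives of every finite order.

\medskip\noindent{\bf Convergence of the sums.} At the radius $\tau_1$, restrict the sums to $j\le n$ for $w$ and to $j\le n-1$ for $\omega$. Let
\[
E_n=\big([1;w]'\big)^2+c\,[k^{-1}\chi;\omega]^2,
\]
with $c$ small and independent of $\nu$. In the energy estimate for $w_j$, we now bound the stretching term crudely by
\[
[1;w\cdot\na u]'\le C_\nu\big([1;w]'+[1;\na w]'\big).
\]
To $\omega$ we apply Lemma \ref{lem.T} with $m=k^{-1}\chi$. By \eqref{hardy}, its source is $O([1;w]+[1;F])$. The last term of \eqref{T} is absorbed by the dissipation of $w$, because $c$ is small. By \eqref{rec}, the terms $[J^{1/2};w]$ are absorbed for $K$ large, independently of $\nu$. Thus $E_n'\le C_\nu E_n+C[1;F]^2$, uniformly in $n$, and $[1;w]_2$ is finite at the radius $\tau_1$.

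\medskip\noindent{\bf The norm of the vorticity.} At any radius $\tau<\tau_1$,
\begin{equation}\label{reg}
\sup_t\big([1;w]+\sn[1;\omega]\big)+\nu[1;\na\omega]_2\ls D_0'=[J^2;w_0]+\sn[J^2;\rot w_0]+[J^3;F]_2+[J^5;w]_2 .
\end{equation}
To prove this, view \eqref{ps} as a Stokes system with force $\tilde F=F-u\cdot\na w-w\cdot\na u$. Since $\pa_yu\preceq1/\chi$, \eqref{hardy} gives $[J^3;\tilde F]_2\ls D_0'$. Test the equation of $w_j$ with $w_j$ and with $\nu\mathbb Aw_j$, and use the $H^2$ regularity of the Stokes operator $\mathbb A$. We obtain
\[
\sup_t\big([1;w]'+\sn[1;\omega]'\big)+\sn[1;\omega]_2'+\nu[1;\na\omega]_2'\ls D_0' .
\]
Next, $(\pa_t-\nu\Delta)\omega=\rot\tilde F$. We apply Lemma \ref{lem.T} with $u=0$ twice.

With $f=\omega$ and $m=\chi$, we get $\sup_t[\chi;\omega]\ls D_0'$. Hence $\sup_t[1;w]\ls D_0'$ by \eqref{rec}.

With $f=\pa_y\omega$ and $m=\sn\,\chi$, the source term is at most $C\nu[k^2;\tilde F]\,[1;\pa_y\omega]$. By \eqref{shift}, any $g$ satisfies $[1;g]\le[1;g]'+[\chi;\pa_yg]$. Taking $g=\pa_y\omega$, we can absorb the source, and we get
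\[
\sup_t\sn[\chi;\pa_y\omega]+\nu[\chi;\na\pa_y\omega]_2\ls D_0' .
\]
Taking $g=\omega$ and $g=\na\omega$ then gives \eqref{reg}. These estimates also hold for truncated sums, so they prove that the left side of \eqref{reg} is finite.

\medskip
Finally, $\omega^Q$, $\omega^R$ and the function $f$ of Section \ref{sec.mix} solve Dirichlet problems with data in $L^2$ and sources in $L^2H^{-1}$. Here $S\in L^2$ by Hardy's inequality. Lemma \ref{lem.T}, with $m=1$ and truncated sums, shows that their Gevrey energy norms are finite at every radius below $\tau_1$. Any power of $J$ can be inserted by lowering the radius. So all the quantities used in Sections \ref{sec.casimir} to \ref{sec.full} are finite.

\end{document}
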